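\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\dm}{\deg_\mu}
\newcommand{\db}{\overline\partial}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[Hermitian-Einstein connections on degenerating manifolds]{The limit of Hermitian-Einstein connections on degenerating projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable bundles on an algebraic one-parameter family of projective manifolds with an arbitrarily singular limit. We first prove a non-Archimedean Donaldson-Uhlenbeck-Yau theorem: the general fibre is semistable if and only if the bundle has an extension with rational weights which is semistable, with the same slope, on every component of a semistable reduction. We then prove that the Hermitian-Einstein connections converge on each component of positive volume, and that the limit is the double dual of the Seshadri graded sheaf of this extension.
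\end{abstract}

\maketitle

\section{Introduction}

Let $p:\X\to B$ be a surjective morphism with connected fibres from a smooth complex projective variety of dimension $n+1\geq 2$ to a smooth curve. Fix a point $0\in B$ with local parameter $t$, and suppose that the fibre $X_0=\sum_iX_i$ is reduced with simple normal crossings. Let $P$ be a projective manifold with a K\"ahler form in the class of an ample line bundle, and let $\psi:\X\to P$ be a morphism which immerses $X_t$ for small $t\neq0$. We write $\omega$ and $L$ for the pull-backs of the form and of the line bundle to any manifold mapping to $P$. By semistable reduction \cite{KKMS}, every algebraic one-parameter family of submanifolds of $P$ can be put in this form, however singular its limit is. Note that $\omega$ may degenerate on $X_0$.

Let $\E$ be a reflexive sheaf of rank $r$ on $\X$, and put $E_t=\E|_{X_t}$. For a coherent sheaf $S$ on a projective manifold of dimension $n$ mapping to $P$, we define
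\[
\dm S=c_1(S)\cdot L^{n-1}-\mu\,\rank(S)\,L^n,\qquad\text{where}\quad
\mu=\frac{c_1(\E)\cdot L^{n-1}\cdot X_t}{r\,L^n\cdot X_t}.
\]
On a disconnected manifold we sum over the components. A torsion-free sheaf is called {\it $\mu$-balanced} if it has $\dm=0$ and all its subsheaves have $\dm\leq0$. If $L^n>0$ on a connected manifold, this is slope semistability with the normalized slope $\mu$. A metric $H$ on a holomorphic bundle is {\it Hermitian-Einstein} if
\begin{equation}\label{Theta}
\Theta_H:=\frac{\ii}{2\pi}F_H\wedge\omega^{n-1}-\mu\,\omega^n\,\mathrm{Id}
\end{equation}
vanishes. By the Donaldson-Uhlenbeck-Yau theorem \cite{NS,D1,D2,UY}, a polystable bundle $E_t$ has such a metric, and its Chern connection $A_t$ is unique. We consider the following problem: {\it does $A_t$ converge as $t\to0$, and which algebraic object describes the limit?}

The corresponding problem for the Hermitian-Yang-Mills flow on a fixed manifold is the question of Bando and Siu \cite{BS}. There the limit is the double dual of the Harder-Narasimhan-Seshadri graded sheaf. This was proved for bundles in \cite{DW2,Sib} and for reflexive sheaves by Li, Zhang and Zhang \cite{LZZ}; see \cite{CLZZ,JZ,Ji2} for recent extensions. Limits of Hermitian-Einstein connections on a fixed projective manifold were identified in \cite{GSTW}. The closest work to ours is that of Chen and Wentworth \cite{CW}, who treat degenerations to a normal variety. For curves, the degeneration of flat connections to parabolic bundles was studied in \cite{DW1}.

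When $X_0$ is reducible, it is not clear even what the candidate for the limit should be. Langton's method \cite{Lt} produces a semistable sheaf on $X_0$, but its restrictions to the components may be unstable and may have the wrong slopes. A limit of the $A_t$ has the same Einstein constant on all components, and it can have holonomy around the double locus. What is needed is a non-Archimedean Hermitian-Einstein metric, of the kind envisaged in the programme of categorical K\"ahler geometry of Haiden, Katzarkov, Kontsevich and Pandit. To our knowledge neither its existence nor the convergence of $A_t$ was known for general degenerations. We prove both.

In Section 2 we attach to each $N\geq1$ a smooth abelian cover $f:\Y_N\to\X$, with group $G$, such that $f^*X_i=ND_i$ with $D_i$ smooth and possibly disconnected. The root $s=t^{1/N}$ is a function on $\Y_N$. Its stabilizer $G_0\subset G$ satisfies $D_i/G_0=X_i$. A {\it model of level $N$} is a $G$-invariant reflexive extension $\F$ to $\Y_N$ of the restriction of $f^*\E$ to $\Y_N\setminus f^{-1}(X_0)$. By Lemma \ref{normal}, this amounts to an extension of $\E$ across $X_0$ with parabolic weights in $\frac1N\mathbb Z$, that is, to a non-Archimedean norm over each divisorial valuation $X_i$. We call $\F$ a {\it Hermitian-Einstein model} if $\F|_{D_i}$ is $\mu$-balanced for every $i$.

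\begin{theorem}\label{A}
There is an integer $N$, depending only on $r$, $\mu$, the dual graph of $X_0$ and the $L$-degrees of the components of the double locus, with the following property. The sheaf $E_t$ is slope semistable for general $t$ if and only if $\E$ has a Hermitian-Einstein model of level $N$.
\end{theorem}

For such a model, $\F|_{D_i}$ has a Seshadri filtration, by which we mean a maximal chain of $G_0$-invariant saturated subsheaves with $\dm=0$. Let $Gr(\F|_{D_i})$ be its graded sheaf. If $L^n\cdot X_i>0$, let $U_i\subset X_i$ be the Zariski open set where $X_0$ is smooth and $\omega|_{X_i}$ is positive. The volumes of the sets $U_i$ add up to that of $X_t$. Near a compact subset of $U_i$ we identify the fibres by a smooth trivialization of $p$.

\begin{theorem}\label{B}
Suppose that $E_t$ is locally free and polystable for small $t\neq0$. Let $\F$ be any Hermitian-Einstein model, and let $L^n\cdot X_i>0$.

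(1) There is a reflexive sheaf $\E_\infty$ on $U_i$ with an admissible Hermitian-Einstein connection $A_\infty$ such that every sequence $t_j\to0$ has a subsequence along which $A_{t_j}$ converges to $A_\infty$, modulo gauge transformations, in $C^\infty_{loc}$ outside a closed set of locally finite $(2n-4)$-dimensional Hausdorff measure. In particular the limit does not depend on the sequence.

(2) On $D_i\cap f^{-1}(U_i)$ there is a $G_0$-equivariant isomorphism
\[
f^*\E_\infty\cong Gr(\F|_{D_i})^{**}.
\]
It identifies the limiting metric with the direct sum of the Hermitian-Einstein metrics which Proposition \ref{stable} attaches to the graded pieces.
\end{theorem}

For curves this gives a monodromy theorem for the Narasimhan-Seshadri correspondence.

\begin{corollary}\label{C}
Let $n=1$, and let $E_t$ be polystable of degree zero for small $t\ne0$, with unitary representation $\varrho_t$. For each $i$, the restriction of $\varrho_t$ to the fundamental group of $X_i\setminus\mathrm{Sing}\,X_0$ converges up to conjugacy as $t\to0$. The eigenvalues of $\varrho_t$ on every vanishing cycle converge to $N$-th roots of unity, where $N$ depends only on $r$ and the dual graph.
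\end{corollary}

Our method comes from \cite{LZZ}. There one regularizes the sheaf by blow-ups and degenerating K\"ahler metrics, builds an approximate critical metric from the filtration, and compares it with the metric under study. The stable quotients are then recovered from rescaled limits of holomorphic maps. Two new difficulties arise when the manifold varies.

First, there is no sheaf on $X_0$ to start from. We find one by minimizing an algebraic Donaldson functional over the models. Destabilizing quotients give directions of descent, as in \cite{Lt,CS}. The descent terminates because the possible critical values form a discrete set, which parallels the gap argument of \cite{DW2,LZZ}.

Second, the filtration of the limit does not deform to $X_t$, and the first eigenvalue of $X_t$ can tend to zero. So the inductive argument of \cite{LZZ} is not available. We replace it by Proposition \ref{compare}, which says that two metrics with small Einstein defect in $L^1$ have locally $L^1$-close connections. Its constant does not involve the global geometry of the manifold.

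Sections 2 and 3 contain the proof of Theorem \ref{A}. Section 4 gives the comparison estimate, and Section 5 constructs approximate Hermitian-Einstein metrics near the central fibre. Theorem \ref{B} and Corollary \ref{C} are proved in Section 6.

\section{Algebraic preliminaries and the energy of a model}

We use a form of Kawamata's covering trick \cite{Ka} which is compatible with changes of $N$. Take for $t$ a rational function on $B$ whose zeros and poles are simple and, apart from $0$, have smooth fibres. Let $A$ be a very ample divisor such that every $A-X_i$ is very ample. Choose general members $R_0,\dots,R_{n+1}\in|A|$ and $R_{i0},\dots,R_{in}\in|A-X_i|$. Together with the fibres over the zeros and poles of $t$, they form a simple normal crossing divisor $\mathcal D$.

Let $\Gamma$ be the group of units on $\X\setminus\mathcal D$. At most $n+1$ components of $\mathcal D$ pass through a given point. Using $t$ and the functions with divisors $R_a-R_b$ and $X_i+R_{ik}-R_b$, we see that $\Gamma$ contains a local equation at that point for each of these components. Let $f:\Y_N\to\X$ be the normalization of $\X$ in the field generated by the $N$-th roots of the elements of $\Gamma$, and let $d=\deg f$. Locally $f$ extracts an $N$-th root of the equation of each branch of $\mathcal D$. Hence $\Y_N$ is smooth, $f$ is flat, $f^*X_i=ND_i$, and $\sum D_i$ has simple normal crossings. If $N$ divides $N'$, then $\Y_{N'}$ covers $\Y_N$, and models pull back to models.

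The inertia group of $D_i$ is cyclic of order $N$ and acts faithfully on $s$. So $G_0$ acts generically freely on $D_i$ with quotient $X_i$. Near the central fibre, $s$ has divisor $\sum D_i$, and its level set $Y_s$ has quotient $Y_s/G_0=X_t$.

A model is determined by its lattices at the generic points of the $D_i$, and these can be any $G$-invariant lattices. It is locally free in codimension two, and its restriction to $D_i$ is torsion-free. We define its {\it energy} by
\begin{equation}
\M(\F)=\frac1d\big(-\ch_2(\F)\cdot L^{n-1}+\mu\,c_1(\F)\cdot L^n\big).
\end{equation}
This number does not change under pull-back to a higher level.

\begin{lemma}\label{hecke}
Let $Q$ be a $G$-invariant torsion-free quotient of $\F|_{D_i}$ of rank $\rho$. Then $\F'=\ker(\F\to Q)$ is a model, and
\[
\M(\F')-\M(\F)=\frac1d\dm Q-\frac{\rho}{2N^2}X_i^2\cdot L^{n-1}.
\]
\end{lemma}

\begin{proof}
The kernel is reflexive because $Q$ is pure of codimension one. Let $\iota:D_i\to\Y_N$ be the inclusion. By the Grothendieck-Riemann-Roch formula, $c_1(\iota_*Q)=\rho D_i$ and $\ch_2(\iota_*Q)=\iota_*c_1(Q)-\frac\rho2D_i^2$. Finally $D_i^2\cdot L^{n-1}=dN^{-2}X_i^2\cdot L^{n-1}$.
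\end{proof}

In what follows $W$ runs over the irreducible components of the intersections $X_i\cap X_j$, $i\neq j$. We put $m_W=W\cdot L^{n-1}\geq0$. Since $X_i\cdot X_0\equiv0$,
\begin{equation}\label{self}
X_i^2\cdot L^{n-1}=-\sum_{W\subset X_i}m_W .
\end{equation}
Call $X_i$ {\it null} if $\dim\psi(X_i)\leq n-2$. On a null component $\omega^{n-1}=0$, so every sheaf has $\dm=0$ and every $W\subset X_i$ has $m_W=0$.

\begin{lemma}\label{lower}
If $E_t$ is semistable for general $t$, then $\M$ is bounded below on the set of all models.
\end{lemma}

\begin{proof}
We use Bogomolov's inequality in the form of \cite[Theorem 3.2]{La}. Let $N_1,\dots,N_n$ be nef divisors with numerically non-trivial product on a complex projective manifold of dimension $n+1$. If a torsion-free sheaf $\F$ of rank $r$ is semistable with respect to this product, then $(c_1(\F)^2-2r\ch_2(\F))\cdot N_2\cdots N_n\geq0$.

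Take $N_1=f^*X_t$ and $N_2=\dots=N_n=L$. A model $\F$ is semistable for this product, since its maximal destabilizing subsheaf would be $G$-invariant and would descend to destabilize the general $E_t$. Write $c_1(\F)=f^*(c_1(\E)+\sum x_iX_i)$ with $x_i\in\mathbb Q$. Bogomolov's inequality and \eqref{self} give
\begin{equation}\label{lb}
\M(\F)\geq-C+\frac1{2r}\sum_{W\subset X_i\cap X_j}m_W(x_i-x_j)^2-\frac1r\sum_ix_i\dm(\E|_{X_i}),
\end{equation}
where $C$ depends only on $\E$.

Intersect $n-1$ general members of a base-point-free multiple of $|L|$. The resulting surface has connected general fibres over $B$ and no component in $X_0$, so its central fibre is connected. It meets exactly the non-null $X_i$, and exactly those $W$ with $m_W>0$. Hence the kernel of the quadratic form in \eqref{lb} consists of the vectors which are constant on the non-null components. The linear term vanishes on this kernel because $\sum_i\dm(\E|_{X_i})=\dm E_t=0$. So the right side of \eqref{lb} is bounded below.
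\end{proof}

\section{The existence of a Hermitian-Einstein model}

We first express models by parabolic data, as in \cite{Bis}. A {\it flagged model} is a model $\G$ of level one together with, for each $i$, a filtration
\[
\G|_{X_i}=\G_i^1\supset\G_i^2\supset\dots\supset\G_i^{r+1}=0
\]
whose quotients $\G_{ik}=\G_i^k/\G_i^{k+1}$ are torsion-free of rank one. A local frame $e_1,\dots,e_r$ of $\G$ is {\it adapted} to $X_i$ if $e_k,\dots,e_r$ restrict to a frame of $\G_i^k$ for all $k$. Such frames exist at all points of $X_i$ of codimension at most two in $\X$.

At the generic point of $W\subset X_i\cap X_j$ there is a frame adapted to $X_i$ which becomes adapted to $X_j$ when $e_k$ is put in position $\tau_W(k)$, for some permutation $\tau_W$. Indeed, choose a basis of the fibre which splits both flags. Extend each basis vector along $X_i$ and along $X_j$ inside the corresponding steps, glue the two extensions, and lift to $\X$.

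Let $\Pi$ be the polytope of weights $a=(a_{ik})$ with $1\geq a_{i1}\geq\dots\geq a_{ir}\geq0$. If $a\in\Pi$ has entries in $\frac1N\mathbb Z$, let $\G^a$ be the model of level $N$ whose lattice along $D_i$ is spanned by the vectors $s^{Na_{ik}}e_k$, where $(e_k)$ is adapted to $X_i$. This does not depend on the frame, because a change of adapted frame has the form
\begin{equation}\label{frame}
e_k'=\sum_{l\geq k}c_{kl}e_l+t\sum_{l<k}c_{kl}e_l .
\end{equation}

\begin{lemma}\label{normal}
Every model of level $N$ has the form $\G^a$.
\end{lemma}

\begin{proof}
Let $V$ be the generic stalk of $\E$. Let $\mathcal O'$ be the semilocal ring of $\Y_N$ at the generic points of $D_i$, and $\Lambda'$ the $\mathcal O'$-lattice of the model. The sets $\Lambda_m=\{e\in V:s^me\in\Lambda'\}$ are lattices over $\mathcal O_{\X,X_i}$, and $t\Lambda_N=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_N$.

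Each eigenspace of $G$ in $\mathbb C(\Y_N)$ is spanned over $\mathbb C(\X)$ by $s^m$ times a unit of $\mathcal O'$, for some $0\leq m<N$. Decomposing $\Lambda'$ into eigenspaces therefore gives $\Lambda'=\sum_{m=0}^N\mathcal O's^m\Lambda_m$. Let $\G$ have the lattice $\Lambda_N$ along $X_i$. Refine the images of the $\Lambda_m$ in $\Lambda_N/t\Lambda_N$ to a complete flag, and take an adapted frame $(e_k)$. Let $Na_{ik}$ be the least $m$ with $e_k\in\Lambda_m$. Then $\Lambda'$ is spanned by the vectors $s^{Na_{ik}}e_k$.
\end{proof}

The next formula is a version of the usual one for the parabolic second Chern character (compare \cite{Li}). Its quadratic part is a Dirichlet energy on the dual graph.

\begin{lemma}\label{quadratic}
We have $\M(\G^a)=\M(\G)+q(a)$, where
\[
q(a)=\sum_{i,k}a_{ik}\dm\G_{ik}+\frac12\sum_{W\subset X_i\cap X_j}m_W\sum_k\big(a_{ik}-a_{j\tau_W(k)}\big)^2 .
\]
\end{lemma}

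\begin{proof}
Put $\nu_{ik}=Na_{ik}$. Every $a$ can be reached from $0$ inside $\Pi$ by steps $a\to a'$ which increase a single $\nu_{ik}$ by one. So it suffices to compare the increments in such a step.

The quotient $Q=\G^a/\G^{a'}$ is a torsion-free sheaf of rank one on $D_i$. Let $z$ be a local equation of $D_i$. Generically $Q$ is spanned by $z^{\nu_{ik}}e_k$, which identifies it with $f^*\G_{ik}\otimes\mathcal O(-\nu_{ik}D_i)|_{D_i}$. By \eqref{frame} this identification is independent of the frame, since $\nu_{il}>\nu_{ik}$ for $l<k$ and $N>\nu_{ik}$.

The identification is an isomorphism in codimension one on $D_i$, except over the sets $W\subset X_i\cap X_j$. There the generator of $Q$ is $z^{\nu_{ik}}w^{\nu_{j\tau_W(k)}}e_k$, where $w$ is an equation of $D_j$. The map $D_i\to X_i$ has degree $d/N$, and the reduced preimage of $W$ has degree $d/N^2$ over $W$. Using \eqref{self}, we get
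\[
\frac1d\dm Q=\frac1N\dm\G_{ik}+\frac1{N^2}\sum_{W\subset X_i}m_W\big(\nu_{ik}-\nu_{j\tau_W(k)}\big).
\]
By Lemma \ref{hecke}, the energy increases by this number plus $\frac1{2N^2}\sum_{W\subset X_i}m_W$. The sum equals $q(a')-q(a)$.
\end{proof}

\begin{lemma}\label{denominator}
There is an integer $N$, depending only on the data in Theorem \ref{A}, such that for every flagged model the function $q$ attains its minimum over $\Pi$ at a point with entries in $\frac1N\mathbb Z$.
\end{lemma}

\begin{proof}
Let $b$ be the denominator of $\mu$. The linear part of $q$ has coefficients in $\frac1b\mathbb Z$. Its Hessian is an integer matrix from a finite list, indexed by the permutations $\tau_W$.

Choose a minimum point lying in a face of $\Pi$ of least dimension. The gradient of $q$ along this face vanishes at that point. If the Hessian were degenerate on the face, $q$ would be constant on a line through the point, and this line would meet a smaller face. So the point is the unique solution of a linear system whose matrix belongs to a finite list of integer matrices and whose right side has entries in $\frac1b\mathbb Z$. Cramer's rule gives $N$.
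\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $N$ be as in Lemma \ref{denominator}, and suppose that the general $E_t$ is semistable. The energies of the models of level $N$ lie in a discrete subgroup of $\mathbb Q$ and are bounded below. So some model $\F$ minimizes the energy at level $N$. By Lemmas \ref{normal}, \ref{quadratic} and \ref{denominator}, no model of any level has smaller energy.

Let $Q$ be a $G$-invariant torsion-free quotient of $\F|_{D_i}$ of rank $\rho$. Pull it back to a level $N'$ divisible by $N$, and apply Lemma \ref{hecke} there. Minimality gives
\[
0\leq\frac{N}{dN'}\dm Q-\frac{\rho}{2N'^2}X_i^2\cdot L^{n-1}.
\]
Multiplying by $N'$ and letting $N'\to\infty$, we obtain $\dm Q\geq0$. In particular $\dm(\F|_{D_i})\geq0$ for all $i$. These numbers add up to $\dm(\F|_{Y_s})=0$, so they all vanish. Hence every $G$-invariant saturated subsheaf of $\F|_{D_i}$ has $\dm\leq0$.

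The values of $\dm$ on all subsheaves of $\F|_{D_i}$ are discrete and bounded above. Since $\dm(S+S')+\dm(S\cap S')=\dm S+\dm S'$, there is a unique largest subsheaf attaining the maximum. It is saturated and $G$-invariant, so the maximum is zero. Thus $\F$ is a Hermitian-Einstein model.

Conversely, let $\F$ be a Hermitian-Einstein model. If the general $E_t$ were unstable, the relative Harder-Narasimhan filtration would give a saturated subsheaf $S\subset\F$ with $\dm(S|_{Y_s})>0$. But $S|_{D_i}$ injects into $\F|_{D_i}$, and so $\dm(S|_{Y_s})=\sum_i\dm(S|_{D_i})\leq0$.
\end{proof}

\section{A basic estimate for two Hermitian metrics}

Let $M$ be a compact complex manifold of dimension $n$ with a closed semipositive $(1,1)$-form $\omega$. For a smooth metric $H$ on a holomorphic bundle of rank $r$ over $M$, define the {\it defect}
\[
\theta(H)=\theta_M(H)=\int_M|\Theta_H|_H .
\]
Here $\Theta_H$ is the endomorphism-valued top-degree form \eqref{Theta}, so $|\Theta_H|_H$ is a measure even where $\omega$ degenerates.

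Given two metrics $K$ and $H$, write $K^{-1}H=e^\xi$, and let $\xi_1\geq\dots\geq\xi_r$ be the eigenvalues of $\xi$. The endomorphism $\sigma=e^{\xi/2}$ is an isometry from $H$ to $K$, and
\[
\sigma\circ D_H\circ\sigma^{-1}-D_K=\alpha-\alpha^*,\qquad\alpha=-(\db\sigma)\sigma^{-1}.
\]
The proof of the next estimate combines the integration by parts of \cite{UY,Si} with the test functions of \cite{BG}.

\begin{proposition}\label{compare}
Let $\Omega\subset M$ be a connected smooth domain with $\omega>0$ on its closure, and let $c_b$ be a median of $\xi_b$ on $\Omega$. If $\delta=\theta(H)+\theta(K)\leq1$, then
\[
\|\alpha\|_{L^1(\Omega)}\leq C\sqrt\delta,\qquad\|\xi_b-c_b\|_{L^1(\Omega)}\leq C .
\]
The constant depends only on $n$, $r$, and the volume and Sobolev-Poincar\'e constant of $\Omega$.
\end{proposition}

\begin{proof}
Let $\varphi$ be a bounded smooth increasing function. We pair the identity $F_H-F_K=\db(e^{-\xi}\partial_Ke^\xi)$ with $\varphi(\xi)\,\omega^{n-1}$ and integrate by parts.

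At a point, use a $K$-orthonormal eigenbasis of $\xi$, and put $\beta=\db\xi$ and $x=\xi_a-\xi_b$. Then
\[
(\db\varphi(\xi))_{ab}=\frac{\varphi(\xi_a)-\varphi(\xi_b)}x\beta_{ab},\quad
(e^{-\xi}\partial_Ke^\xi)_{ba}=\frac{e^x-1}x\overline{\beta_{ab}},\quad
\alpha_{ab}=-\frac{e^{x/2}-1}x\beta_{ab},
\]
with the limiting values when $x=0$. It follows that
\begin{multline}\label{identity}
\int_M\sum_{a,b}\big(\varphi(\xi_a)-\varphi(\xi_b)\big)\coth\Big(\frac{\xi_a-\xi_b}4\Big)\,\ii\overline{\alpha_{ab}}\wedge\alpha_{ab}\wedge\omega^{n-1}\\
=2\pi\int_M\tr\big(\varphi(\xi)(\Theta_H-\Theta_K)\big)\leq C\delta\sup|\varphi| .
\end{multline}
The last inequality holds because $\varphi(\xi)$ is self-adjoint for both metrics. Every term on the left is non-negative.

Put $\kappa=1/(2n+1)$ and $\langle y\rangle=(1+y^2)^{1/2}$. For $c\in\mathbb R$, choose $\varphi$ with $\varphi(c)=0$ and $\varphi'(y)=\langle y-c\rangle^{-1-\kappa}$. It is bounded independently of $c$. We have
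\[
|\varphi(\xi_a)-\varphi(\xi_b)|\geq C^{-1}\min(1,|x|)\langle\xi_b-c\rangle^{-1-\kappa},\qquad|\coth(x/4)|\geq\max(1,4/|x|).
\]
Hence \eqref{identity} implies
\begin{equation}\label{weighted}
\int_\Omega\sum_{a,b}\langle\xi_b-c\rangle^{-1-\kappa}|\alpha_{ab}|^2\,\omega^n\leq C\delta\qquad\text{for every }c\in\mathbb R.
\end{equation}

The function $\xi_b$ is Lipschitz. Where it is differentiable, its derivative in any direction is an eigenvalue of the compression of the corresponding derivative of $\xi$ to the $\xi_b$-eigenspace. On that block $\beta=-2\alpha$. So \eqref{weighted} shows that the function
\[
v_b=\int_0^{\xi_b-c_b}\langle y\rangle^{-(1+\kappa)/2}dy
\]
satisfies $\|dv_b\|^2_{L^2(\Omega)}\leq C\delta$. It has median zero, so the Sobolev-Poincar\'e inequality bounds its norm in $L^{2(n+1)/n}(\Omega)$. Since $1+|v_b|\geq C^{-1}\langle\xi_b-c_b\rangle^{(1-\kappa)/2}$ and $(1-\kappa)(n+1)/n=1+\kappa$, we obtain
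\[
\int_\Omega\langle\xi_b-c_b\rangle^{1+\kappa}\omega^n\leq C .
\]
This gives the second assertion. The first follows from it, from \eqref{weighted} with $c=c_1,\dots,c_r$, and from the Cauchy-Schwarz inequality.
\end{proof}

\section{$L^1$-approximate Hermitian-Einstein metrics}

We shall use two standard results. Call a closed set {\it negligible} if it has locally finite $(2n-4)$-dimensional Hausdorff measure.

The first is Uhlenbeck compactness (\cite{UY,Na,Ti}; see \cite{CW} for varying complex structures). Consider Hermitian-Einstein connections with bounded Einstein constants and bounded $L^2$ norms of curvature, for K\"ahler structures converging in $C^\infty_{loc}$. Then a subsequence converges, modulo gauge transformations, in $C^\infty_{loc}$ outside a negligible set.

The second is \cite[Theorem 2]{BS}. A Hermitian-Einstein bundle with $L^2$ curvature, defined outside a negligible set, extends as a reflexive sheaf, and the metric is smooth wherever that sheaf is locally free. We also recall that homomorphisms of reflexive sheaves extend across negligible sets.

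Let $M$ be a projective manifold of dimension $n$ on which $G_0$ acts, transitively on the components. Let $\psi:M\to P$ be an invariant morphism with $\dim\psi(M)\geq n-1$. Fix an invariant K\"ahler form $\eta$ and put $\omega_\epsilon=\omega+\epsilon\eta$. An equivariant bundle $Q$ is called {\it stable} if $\dm Q=0$ and $\dm S<0$ for all invariant subsheaves with $0<\rank S<\rank Q$.

\begin{lemma}\label{eps}
Let $Q$ be stable. For small $\epsilon>0$ it has an invariant $\omega_\epsilon$-Hermitian-Einstein metric $H_\epsilon$. The Einstein constants and the norms $\|F_{H_\epsilon}\|_{L^2(\omega_\epsilon)}$ are bounded, and the defect with respect to $\omega$ satisfies $\theta(H_\epsilon)=O(\sqrt\epsilon)$.
\end{lemma}

\begin{proof}
The values of $\dm$ are discrete. The numbers $c_1(S)\cdot L^{n-1-k}\cdot[\eta]^k$ are bounded above for $S\subset Q$, by the Chern-Weil formula. Hence $Q$ is equivariantly $\omega_\epsilon$-stable for small $\epsilon$. The Donaldson-Uhlenbeck-Yau theorem, in the equivariant form \cite[Theorem 1]{Si}, gives an invariant metric with
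\[
\frac{\ii}{2\pi}F_{H_\epsilon}\wedge\omega_\epsilon^{n-1}=\mu_\epsilon\omega_\epsilon^n\,\mathrm{Id}.
\]
If $L^n>0$, then $\mu_\epsilon=\mu+O(\epsilon)$. If $L^n=0$, then $\omega^n=0$, the $\omega_\epsilon$-degree of $Q$ is $O(\epsilon)$, and the volume is at least $\epsilon/C$. In both cases $\mu_\epsilon$ is bounded, and $\mu_\epsilon\omega_\epsilon^n-\mu\omega^n$ has total variation $O(\epsilon)$. The Chern-Weil identity for $\ch_2$ then bounds the $L^2$ norm of the curvature.

The form $\omega_\epsilon^{n-1}-\omega^{n-1}$ is positive. Write its product with $\omega_\epsilon$ as $\rho\,\omega_\epsilon^n$. Then $0\leq\rho\leq1$ and $\int\rho\,\omega_\epsilon^n=O(\epsilon)$, so
\[
\int_M\big|F_{H_\epsilon}\wedge(\omega_\epsilon^{n-1}-\omega^{n-1})\big|\leq C\int_M|F_{H_\epsilon}|_{\omega_\epsilon}\,\rho\,\omega_\epsilon^n=O(\sqrt\epsilon).\qedhere
\]
\end{proof}

We next let $\epsilon\to0$. Existence theorems of this kind go back to \cite{BS}; see also \cite{Ch,JL,Ji1}. We include a proof because we need the convergence of these particular metrics.

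\begin{proposition}\label{stable}
Let $Q$ be stable and $\dim\psi(M)=n$. Let $M^\circ$ be an invariant dense Zariski open set on which $\omega>0$ and $G_0$ acts freely.

(1) There are $\epsilon_j\to0$ and constants $c_j$ such that $e^{-c_j}H_{\epsilon_j}$ converges, in $C^\infty_{loc}$ outside a negligible subset of $M^\circ$, to an invariant Hermitian-Einstein metric $H_Q$ on $Q|_{M^\circ}$.

(2) Let $J\subset M$ be a prime divisor with $\dim\psi(J)=n-1$. Near a general point of $J$ there are coordinates $(w,z')$ with $J=\{w=0\}$ and with the following property. For $z'$ in a set of positive measure, local holomorphic frames of $Q$ and $Q^*$ are square integrable for $H_Q$ on a disc $\{|w|<\rho\}\times\{z'\}$.
\end{proposition}

\begin{proof}
Apply Uhlenbeck compactness on $M^\circ/G_0$. We get a sequence $H_j=H_{\epsilon_j}$ whose connections converge to a Hermitian-Einstein bundle $E'$ on $M^\circ\setminus\Sigma$, with $\Sigma$ negligible. Fix an invariant metric $K$ with $\theta(K)<1/2$, and let $\iota_j:(Q,K)\to(Q,H_j)$ be the identity.

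The Laplacian of $\log|\iota_j|^2$ for $\omega_{\epsilon_j}$ is locally bounded below on $M^\circ$. By Proposition \ref{compare} there are constants $c_j$ such that $\log|\iota_j|^2-c_j$ is bounded in $L^1_{loc}(M^\circ)$. This function is therefore locally bounded above, and it does not tend to $-\infty$ on an open set. After passing to a subsequence, $e^{-c_j/2}\iota_j$ converges smoothly to a non-zero equivariant holomorphic map $\phi:Q\to E'$. This map extends across $\Sigma$. Let $k\geq1$ be its rank and $S$ its kernel. We claim that $S=0$.

For a nowhere vanishing holomorphic section $\zeta$ of a Hermitian holomorphic bundle, we have
\[
\ii\partial\db\log|\zeta|^2=-\frac{\langle\ii F\zeta,\zeta\rangle}{|\zeta|^2}+\gamma(\zeta),
\]
where $\gamma(\zeta)\geq0$ is the square of the second fundamental form of the line spanned by $\zeta$. Apply this to $\zeta=\Lambda^k\iota_j$, using any invariant smooth metric $K'$ on the source. Multiplying by $\omega^{n-1}$ and integrating gives
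\[
\int_M\gamma(\Lambda^k\iota_j)\wedge\omega^{n-1}\leq C\big(\theta(K')+\theta(H_j)\big),
\]
where $C$ depends only on the rank. The limit $\Lambda^k\phi$ spans $\det(Q/S)^*\otimes\det(\mathrm{Im}\,\phi)$. Hence $\gamma(\Lambda^k\phi)\geq\gamma_S$, where $\gamma_S$ is the square of the second fundamental form of $S$ for $K'$. Fatou's lemma yields
\begin{equation}\label{gammaS}
\int_{M^\circ}\gamma_S\wedge\omega^{n-1}\leq C\theta(K').
\end{equation}

This bound implies that $S$ is algebraic. Indeed, embed $Q$ as a subbundle of a sum of copies of a line bundle, so that $S$ defines a meromorphic map from $M^\circ$ to a Grassmannian. The pull-back of the Pl\"ucker form is at most $C(\gamma_S+\eta)$. By Crofton's formula, almost every ratio $h$ of linear forms in the Pl\"ucker coordinates satisfies $\int h^*\omega_{FS}\wedge\omega^{n-1}<\infty$. Choose a hypersurface $T\subset P$ which contains $\psi(M\setminus M^\circ)$ but not $\psi(M)$. The image of $(\psi,h)$ in $(P\setminus T)\times\mathbb P^1$ is analytic of dimension $n$ and has finite volume. Its closure is algebraic by the theorems of Bishop \cite{Bi} and Chow. So $h$ is algebraic over the function field and meromorphic on $M^\circ$, and hence it is rational.

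Thus $S$ extends to an invariant saturated subsheaf of $Q$ on $M$. The Chern-Weil formula and \eqref{gammaS} give $\dm S\geq-C\theta(K')$. Taking $K'=H_j$ and $j\to\infty$, we get $\dm S\geq0$. By stability $S=0$.

The functions $\log|\det(e^{-c_j/2}\iota_j)|$ have locally bounded Laplacians and are locally bounded above. Harnack's inequality now shows that $\det\phi$ has no zeros. So $\phi$ is an isomorphism. Pulling back the metric of $E'$ and applying \cite[Theorem 2]{BS} proves (1).

For (2), take for $z'$ functions pulled back from $P$ which restrict to coordinates on $J$. Then $\omega_\epsilon\geq C^{-1}\ii\sum dz'_a\wedge d\overline z'_a$. Let $m_j(z')$ be the integral of the norm of the restriction of $F_{H_j}$ to the disc $\{|w|<\rho\}\times\{z'\}$. The region $\{|w|<\rho\}$ has $\omega_\epsilon$-volume $O(\rho^2)$. So Lemma \ref{eps} and the Cauchy-Schwarz inequality give $\int m_j(z')\,dz'\leq C\rho$.

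Fix a small $\rho$. By Fatou's lemma, $\liminf m_j(z')$ is as small as we wish for $z'$ in a set of positive measure. We may also assume that the corresponding closed discs miss $\Sigma$ and meet $M\setminus M^\circ$ at most in their centres. Let $e$ be a member of a holomorphic frame of $Q$ or $Q^*$, and let $u_j=\log|e|^2$, computed with $e^{-c_j}H_j$. On such a disc $u_j$ is bounded on the boundary, and $\ii\partial\db u_j\geq-|F_{H_j}|$. Along a subsequence with $m_j(z')$ small, Green's formula gives
\[
u_j(w)\leq C+\int\log\frac{2\rho}{|w-w'|}\,d\lambda_j(w'),
\]
where $\lambda_j$ is a positive measure of mass at most one. By Jensen's inequality $e^{u_j}$ is bounded in $L^1$. Fatou's lemma finishes the proof.
\end{proof}

We return to the family. Suppose that $E_t$ is locally free for small $t\neq0$, and let $\F$ be a Hermitian-Einstein model on $\Y=\Y_N$. We regularize it as in \cite{BS,LZZ}. Choose an equivariant modification $\mathcal Z\to\Y$, with $\mathcal Z$ smooth and projective, which is an isomorphism outside the singular set of $\F$ and on which the pull-back $\Phi$ of $\F$ modulo torsion is locally free. The singular set has dimension at most $n-2$. So $\omega^{n-1}$ vanishes on every exceptional divisor, and the fibres $Y_s$ are unchanged for small $s\ne0$.

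For each non-null $X_i$, fix a Seshadri filtration of $\F|_{D_i}$. Let $M_i$ be an equivariant resolution of the strict transform of $D_i$ on which this filtration induces a filtration of $\Phi$ by subbundles. We can arrange that $M_i\to D_i$ is an isomorphism outside a set of codimension two in $D_i$. Divisors lying over that set have $L$-degree zero. Hence the successive quotients $Q_{i1},Q_{i2},\dots$ on $M_i$ are stable.

Choose an invariant divisor $J_i\subset M_i$ whose complement $M_i^\circ$ maps isomorphically into the smooth locus of the central fibre, and on which $G_0$ acts freely. If $L^n\cdot X_i>0$, we also require $\omega>0$ on $M_i^\circ$. In that case let $A^i$ be the Chern connection of $\bigoplus_a(Q_{ia},H_{Q_{ia}})$ on $M_i^\circ$.

\begin{proposition}\label{approx}
There are $G_0$-invariant smooth metrics $K_m$ on $\Phi$, each defined near the central fibre of $\mathcal Z$, such that:

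(1) $\limsup_{s\to0}\theta_{Y_s}(K_m)\leq1/m$;

(2) if $L^n\cdot X_i>0$, the Chern connections of $K_m|_{M_i^\circ}$ converge to $A^i$, modulo equivariant isometries, in $C^\infty_{loc}$ outside a negligible set.
\end{proposition}

\begin{proof}
The first two steps follow \cite{DW2,Sib,LZZ}. Split the filtration on $M_i$ smoothly and equivariantly. Give $Q_{ia}$ the metric $\lambda^{2a}H_a$, where $H_a$ is given by Lemma \ref{eps} for a small $\epsilon$. When $L^n\cdot X_i>0$, take $H_a$ from the sequence of Proposition \ref{stable}. As $\lambda\to\infty$, the Chern connection converges smoothly, after the obvious rescaling, to $\bigoplus D_{H_a}$. We thus get invariant metrics $K$ on $\Phi|_{M_i}$ with arbitrarily small defect which, when $L^n\cdot X_i>0$, approximate $A^i$ in the sense of (2).

We now modify such a $K$ near $J_i$. Let $K_0$ be a fixed invariant metric on $\Phi$ over $\mathcal Z$. Let $\ell<0$ be the invariant logarithm of the squared norm of a defining section of $J_i$. Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
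\[
K^R=\chi(-\ell/R)K+\big(1-\chi(-\ell/R)\big)K_0 .
\]
These metrics are uniformly equivalent to $K_0$. Their curvatures are bounded by $C\eta$ outside $\{R\leq-\ell\leq2R\}$, and by $C(\eta+R^{-2}\ii\partial\ell\wedge\db\ell)$ on that set. Since $\partial\db\ell$ is bounded off $J_i$, integration by parts gives
\[
\int_{\{R\leq-\ell\leq2R\}}\ii\partial\ell\wedge\db\ell\wedge\omega^{n-1}\leq CR .
\]
Hence $\theta(K^R)\to\theta(K)$ as $R\to\infty$. Moreover $K^R=K$ on any given compact subset of $M_i^\circ$ when $R$ is large.

The difference $K^R-K_0$ has compact support in $M_i^\circ$. Extend these differences smoothly and invariantly to $\mathcal Z$, with disjoint supports meeting the central fibre only in the sets $M_i^\circ$, and add them to $K_0$. With suitable choices we obtain metrics $K_m$ near the central fibre which satisfy (2) and $\sum_i\theta_{M_i}(K_m)\leq1/m$.

It remains to check that no defect is lost as $s\to0$. Let $\eta'$ be a K\"ahler form on $\mathcal Z$. On $Y_s$ we have $|\Theta_{K_m}|\leq C_m\eta'\wedge\omega^{n-1}$. The positive measures $\eta'\wedge\omega^{n-1}\wedge[Y_s]$ converge weakly to $\eta'\wedge\omega^{n-1}\wedge[\mathrm{div}\,s]$. The limit gives no mass to the exceptional components, to the components over null $X_i$, or to proper analytic subsets of the other components. So a small neighbourhood of these sets contributes arbitrarily little to $\theta_{Y_s}(K_m)$ for small $s$. Outside that neighbourhood $Y_s$ converges smoothly to the union of the $M_i^\circ$. This proves (1).
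\end{proof}

\section{Proof of Theorem \ref{B}}

Let $H_t$ be a Hermitian-Einstein metric on $E_t$. The $L^2$ norm of its curvature is given by Chern numbers and is independent of $t$. So any sequence $t_j\to0$ has a subsequence along which $A_{t_j}$ converges on $U_i$, outside a negligible set. The limit extends to a reflexive sheaf $\E_\infty$ with an admissible Hermitian-Einstein connection $A_\infty$. We first identify $A_\infty$ on $M_i^\circ$.

Choose $s_j$ with $s_j^N=t_j$. The metric $f^*H_{t_j}$ on $\Phi|_{Y_{s_j}}$ is smooth and $G_0$-invariant, and its defect is zero. Let $\Omega\Subset M_i^\circ$ be a connected smooth domain, and transport it to $Y_{s_j}$ by the trivialization. The volumes and Sobolev-Poincar\'e constants of these domains are uniformly controlled.

Apply Proposition \ref{compare} on $Y_{s_j}$ to $f^*H_{t_j}$ and $K_m$, where $m\geq2$. By Proposition \ref{approx}(1), it gives equivariant isometries $\sigma_{j,m}$ such that
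\[
\limsup_{j\to\infty}\big\|\sigma_{j,m}\circ f^*A_{t_j}\circ\sigma_{j,m}^{-1}-D_{K_m}\big\|_{L^1(\Omega)}\leq C_\Omega\,m^{-1/2}.
\]
For fixed $m$, the restriction of $D_{K_m}$ to $Y_{s_j}$ converges smoothly on $\Omega$ to its restriction to $M_i^\circ$. We combine this with Proposition \ref{approx}(2) and take a diagonal sequence. We obtain equivariant isometries
\[
u_m:\bigoplus_a(Q_{ia},H_{Q_{ia}})\longrightarrow f^*\E_\infty,
\]
defined on an exhaustion of the complement of a negligible set in $M_i^\circ$. Their covariant derivatives with respect to $A^i$ and $f^*A_\infty$ tend to zero in $L^1_{loc}$. By Rellich's theorem a subsequence converges almost everywhere to an equivariant isometry $u$ with zero covariant derivative. So $u$ is smooth, parallel and holomorphic.

The connection $A^i$ was chosen independently of the sequence $t_j$. Hence any two limits are isomorphic, by a parallel isometry, over a dense Zariski open subset of $U_i$ minus a negligible set. Where both sheaves are locally free, this isometry and its inverse are bounded and holomorphic. By the Riemann and Hartogs extension theorems they extend to $U_i$. This proves (1).

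To prove (2), we must extend $u$ and $u^{-1}$ across each prime divisor $J\subset J_i$ whose image in $D_i$ is a divisor meeting $f^{-1}(U_i)$. Such a divisor satisfies $\dim\psi(J)=n-1$. Near its general point, $f^*\E_\infty$ is a bundle with a smooth metric.

Let $e$ be a member of a local holomorphic frame of $Q_{ia}$. By Proposition \ref{stable}(2), $u(e)$ is square integrable on the transversal discs for a set of $z'$ of positive measure. Its Laurent coefficients of negative order in $w$ are holomorphic in $z'$ and vanish on that set. So they vanish identically, and $u$ extends across the general point of $J$. The same argument, applied to $Q_{ia}^*$, extends $u^{-1}$.

Thus $u$ is an isomorphism between $Gr(\F|_{D_i})^{**}$ and $f^*\E_\infty$ outside a set of codimension two in $D_i\cap f^{-1}(U_i)$. Both sheaves are reflexive, so the isomorphism extends. \qed

\begin{proof}[Proof of Corollary \ref{C}]
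Take $\psi$ to be an embedding of $\X$, so that $U_i=X_i\setminus\mathrm{Sing}\,X_0$ for all $i$. Here $\mu=0$ and every $m_W$ equals $1$. Hence the integer $N$ of Theorem \ref{A} depends only on $r$ and the dual graph. The connections $A_t$ are flat, and negligible sets are empty. Theorem \ref{B}(1) therefore gives the convergence of the restricted representations.

For $n=1$ the metrics $H_\epsilon$ of Lemma \ref{eps} are flat, and they can be chosen independent of $\epsilon$. So $A^i$ extends as a smooth flat connection on the compact curve $D_i$. The $N$-th power of a small loop around a node in $X_i$ lifts to a loop bounding a disc in $D_i$. By Theorem \ref{B}(2), its limiting holonomy is trivial.
\end{proof}

\begin{thebibliography}{KKMS}
\bibitem[BS]{BS} S. Bando and Y.-T. Siu, Stable sheaves and Einstein-Hermitian metrics, in {\it Geometry and analysis on complex manifolds}, World Scientific, 1994, 39--50.
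\bibitem[Bi]{Bi} E. Bishop, Conditions for the analyticity of certain sets, Michigan Math. J. 11 (1964).
\bibitem[Bis]{Bis} I. Biswas, Parabolic bundles as orbifold bundles, Duke Math. J. 88 (1997).
\bibitem[BG]{BG} L. Boccardo and T. Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, J. Funct. Anal. 87 (1989).
\bibitem[Ch]{Ch} X. Chen, Admissible Hermitian-Yang-Mills connections over normal varieties, arXiv:2205.12305.
\bibitem[CS]{CS} X. Chen and S. Sun, Algebraic tangent cones of reflexive sheaves, Int. Math. Res. Not. (2020).
\bibitem[CW]{CW} X. Chen and R. Wentworth, A Donaldson-Uhlenbeck-Yau theorem for normal varieties and semistable bundles on degenerating families, arXiv:2108.06741.
\bibitem[CLZZ]{CLZZ} Z. Chen, C. Li, C. Zhang and X. Zhang, Long-time behavior of the Hermitian-Yang-Mills flow on non-K\"ahler manifolds, arXiv:2601.05614.
\bibitem[DW1]{DW1} G. Daskalopoulos and R. Wentworth, Local degeneration of the moduli space of vector bundles and factorization of rank two theta functions I, Math. Ann. 297 (1993).
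\bibitem[DW2]{DW2} G. Daskalopoulos and R. Wentworth, Convergence properties of the Yang-Mills flow on K\"ahler surfaces, J. Reine Angew. Math. 575 (2004).
\bibitem[D1]{D1} S. K. Donaldson, Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles, Proc. London Math. Soc. 50 (1985).
\bibitem[D2]{D2} S. K. Donaldson, Infinite determinants, stable bundles and curvature, Duke Math. J. 54 (1987).
\bibitem[GSTW]{GSTW} D. Greb, B. Sibley, M. Toma and R. Wentworth, Complex algebraic compactifications of the moduli space of Hermitian-Yang-Mills connections on a projective manifold, arXiv:1810.00025.
\bibitem[JL]{JL} T. Jiang and J. Li, Kobayashi-Hitchin correspondence for saturated reflexive parabolic sheaves on K\"ahler manifolds, arXiv:2506.03579.
\bibitem[JZ]{JZ} T. Jiang and Y. Zhang, Yang-Mills-Higgs limits of reflexive Higgs sheaves, arXiv:2610.35742.
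\bibitem[Ji1]{Ji1} S. Jinnouchi, The Kobayashi-Hitchin correspondence for nef and big classes, arXiv:2603.10312.
\bibitem[Ji2]{Ji2} S. Jinnouchi, The canonical structures of the limit of the Yang-Mills flows for nef and big classes, arXiv:2608.15007.
\bibitem[Ka]{Ka} Y. Kawamata, Characterization of abelian varieties, Compositio Math. 43 (1981).
\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, {\it Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.
\bibitem[La]{La} A. Langer, Semistable sheaves in positive characteristic, Ann. of Math. 159 (2004).
\bibitem[Lt]{Lt} S. Langton, Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. 101 (1975).
\bibitem[Li]{Li} J. Li, Hermitian-Einstein metrics and Chern number inequalities on parabolic stable bundles over K\"ahler manifolds, Comm. Anal. Geom. 8 (2000).
\bibitem[LZZ]{LZZ} J. Li, C. Zhang and X. Zhang, The limit of the Hermitian-Yang-Mills flow on reflexive sheaves, arXiv:1704.07076.
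\bibitem[Na]{Na} H. Nakajima, Compactness of the moduli space of Yang-Mills connections in higher dimensions, J. Math. Soc. Japan 40 (1988).
\bibitem[NS]{NS} M. S. Narasimhan and C. S. Seshadri, Stable and unitary vector bundles on a compact Riemann surface, Ann. of Math. 82 (1965).
\bibitem[Sib]{Sib} B. Sibley, Asymptotics of the Yang-Mills flow for holomorphic vector bundles over K\"ahler manifolds: the canonical structure of the limit, J. Reine Angew. Math. 706 (2015).
\bibitem[Si]{Si} C. Simpson, Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization, J. Amer. Math. Soc. 1 (1988).
\bibitem[Ti]{Ti} G. Tian, Gauge theory and calibrated geometry I, Ann. of Math. 151 (2000).
\bibitem[UY]{UY} K. Uhlenbeck and S.-T. Yau, On the existence of Hermitian-Yang-Mills connections in stable vector bundles, Comm. Pure Appl. Math. 39 (1986).
\end{thebibliography}

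\end{document}
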